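# The sharp constant in the KKL, BKKKL and Keller influence theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keller proved that a Boolean function on $[0,1]^n$ with mean $p$ has a variable with entropy influence at least $c\,p(1-p)\log_2 n/n$. We determine the optimal bound. For fixed $p\le 1/2$ it is asymptotic to $(1-p)\ln\frac1{1-p}\cdot\log_2 n/n$. We also find the sharp constant for every symmetric concave notion of influence, on the continuous cube and on powers of any fixed finite probability space. In particular, the least possible maximal influence of a balanced function on $\{0,1\}^n$ is $(1+o(1))\ln n/n$. This closes the factor-2 gap between the Kahn–Kalai–Linial bound and the tribes function.

## 1. Introduction

Let $(\Omega,\pi)$ be either $[0,1]$ with Lebesgue measure, or a finite probability space with at least two points and no null points. Put $\mu=\pi^{\otimes n}$, and let $E_i$ average over the $i$-th coordinate. All functions are Borel. Keller's *$h$-influences* of $f:\Omega^n\to\{0,1\}$ are
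$$I_i(f)=\mathbb E\,h(E_if),\qquad I(f)=\sum_i I_i(f).$$
We call $h:[0,1]\to[0,\infty)$ *admissible* if it is concave, $h(t)=h(1-t)$ and $h(0)=0$. The choice $h=\mathbf 1_{(0,1)}$ gives the classical influence. The binary entropy $h=H_2$ gives the entropy influence. Write $p=\mathbb Ef$.

### Previous results

Kahn, Kalai and Linial [KKL] proved that on the uniform cube some classical influence is at least $c\,p(1-p)\log n/n$. Bourgain, Kahn, Kalai, Katznelson and Linial [BKKKL] extended this to $[0,1]^n$. Keller's main theorem [K] gives the same bound for $h=H_2$, and hence for all $h\ge H_2$. The later extensions [KMS, CL] treat other influences, also up to constant factors.

To my knowledge, the best known constant on the uniform cube is the one in
$$\max_i I_i(f)\ge (2-o(1))\,p(1-p)\frac{\ln n}{n};$$
see [KKL], Falik–Samorodnitsky [FS] and Rossignol [R]. The last two papers also treat biased cubes, where their constant is governed by the log-Sobolev constant. For balanced functions the displayed bound is $\frac12\ln n/n$, whereas the tribes function of Ben-Or and Linial [BL] gives $\ln n/n$.

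Falik and Samorodnitsky proved
$$I(f)\ge 2p(1-p)\ln\frac{4p(1-p)}{\sum_i I_i(f)^2}$$
and conjectured that $2$ can be replaced by $2/\ln2$. They noted that this would make $4/\ln^22$ the optimal asymptotic constant in $\sum_iI_i^2\ge c\,p^2(1-p)^2\ln^2n/n$.

### New results

Define
$$\varphi(t)=t\ln\frac1t,\qquad \Lambda(p)=\varphi(\max\{p,1-p\}),\qquad \kappa=\inf_{A\subset\Omega,\ 0<\pi(A)<1}\frac{h(\pi(A))}{\varphi(\pi(A))}.$$
Note that $p(1-p)\le\Lambda(p)\le\min\{p,1-p\}$.

**Theorem 1.** Fix $(\Omega,\pi)$, an admissible $h$, and $\varepsilon>0$. There is $\delta_0>0$ such that for all $n$, all $0<\delta\le\delta_0$ and all $f:\Omega^n\to\{0,1\}$,
$$\sum_iI_i(f)^2\le\delta\,p(1-p)\quad\Longrightarrow\quad I(f)\ge(1-\varepsilon)\,\kappa\,\Lambda(p)\ln\frac1\delta .$$

**Theorem 2.** Fix $(\Omega,\pi)$ and an admissible $h$, and let $n\to\infty$.

(a) Uniformly over all $f:\Omega^n\to\{0,1\}$,
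$$\max_iI_i(f)\ \ge\ \Big(\frac1n\sum_iI_i(f)^2\Big)^{1/2}\ \ge\ (1-o(1))\,\kappa\,\Lambda(p)\frac{\ln n}{n}.$$

(b) For each fixed $p\in(0,1)$ there are $f_n$ with $\mathbb Ef_n\to p$ and $\max_iI_i(f_n)\le(\kappa\Lambda(p)+o(1))\ln n/n$. The mean can be taken exactly $p$ on $[0,1]^n$, and exactly $1/2$ on the uniform cube.

The least possible maximal influence therefore has the following asymptotics.

| Setting | $\kappa$ | Least maximal influence |
|---|---|---|
| Keller: $[0,1]^n$, entropy influence | $1/\ln 2$ | $\Lambda(p)\log_2n/n$ |
| BKKKL: $[0,1]^n$, classical influence | $e$ | $e\,\Lambda(p)\ln n/n$ |
| KKL: uniform cube, classical influence | $2/\ln2$ | $2\Lambda(p)\log_2n/n$ |

Thus the optimal asymptotic constant in Keller's theorem is $c=1$, and $p(1-p)$ can be replaced by the larger, optimal function $\Lambda(p)$. We also obtain the Falik–Samorodnitsky conjecture in the limit $\sum_i I_i^2/(p(1-p))\to0$, and their predicted constant $4/\ln^22$. We do not claim the non-asymptotic form of their conjecture.

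### Method

For tribes, the right constant appears when the input is revealed one whole tribe at a time. We construct a similar way of revealing the input of any function with small influences and logarithmic total influence. Section 3 smooths and restricts the function so that the boundary measure in a typical direction is close to a product measure. Section 4 uses the marginals of these measures to group the coordinates into blocks. Section 5 reveals the blocks in order and applies edge-isoperimetry inside each one.

Several tools have precedents. Martingale proofs of KKL appear in [FS, R], and a proof by random restrictions in [KKKMS]. Decorrelation by random conditioning is the pinning idea of [M, RT]. Our grouping uses min-hashing [Br], and Section 5 is in the spirit of Bobkov [Bo]. Standard facts on entropy and variance can be found in [BLM].

## 2. Preliminaries

In Sections 2–5, $\Omega$ is finite. Put $\omega=\min_z\pi(z)$ and $B=1+\ln(1/\omega)$. Theorem 1 is trivial if $\kappa=0$, so we rescale $h$ to have $\kappa=1$. Implicit constants may depend on $\pi$ and $h$.

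Let $E_R$ average over the coordinates in $R$, let $\Delta_i=1-E_i$, and let $g=\sum_Sg_S$ be the Efron–Stein decomposition. A *$\rho$-random* set contains each coordinate independently with probability $\rho$. Unmarked norms are $L^2$ norms, $D$ is relative entropy, and $\operatorname{Ent}F=\mathbb E[F\ln F]-\mathbb EF\ln\mathbb EF$. A subscript on $\operatorname{Ent}$, $\operatorname{Var}$ or $\operatorname{Cov}$ indicates the coordinates integrated over.

For $g:\Omega^n\to[0,1]$ define
$$u_i=(\operatorname{Var}_ig)^{1/2},\qquad a_i=\mathbb Eu_i,\qquad w_i=\mathbb Eu_i^2,\qquad u_{ij}=\big(E_iE_j(\Delta_i\Delta_jg)^2\big)^{1/2}\quad(i\ne j),$$
and put $u_{ii}=0$. These take values in $[0,1]$, and $w_i\le a_i$. The function $u_i$ does not depend on $x_i$, and $u_{ij}$ depends on neither $x_i$ nor $x_j$. We have
$$\mathbb E|g-E_Rg|\le\sum_{i\in R}a_i,\qquad \sum_{i,j}\mathbb Eu_{ij}^2\le\sum_S|S|^2\|g_S\|^2. \tag{1}$$

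The triangle inequality in $L^2(x_i)$ gives $\operatorname{Var}_ju_i\le u_{ij}^2$. Hence $\operatorname{Var}_j(u_i^2)\le4(\max_{x_j}u_i)^2u_{ij}^2$. Using also $\operatorname{Ent}F\le\operatorname{Var}F/\mathbb EF$, we get
$$\operatorname{Var}_j(u_i^2)^{1/2}\le\tfrac2\omega(E_ju_i)\,u_{ij},\qquad \operatorname{Ent}_j(u_i^2)\le\tfrac4\omega u_{ij}^2. \tag{2}$$

Extend influences to real functions by $I_i(g)=\int_{\mathbb R}I_i(\mathbf 1_{g>s})\,ds$. On one fiber this is the Lovász extension of the submodular function $A\mapsto h(\pi(A))$, so it is convex [L]. By symmetry of $h$ it is a seminorm on $\mathbb R^\Omega$, and it vanishes exactly on constants. Consequently
$$I_i(g)\asymp a_i(g),\qquad I_i(E_Rg)\le I_i(g),\qquad a_i(E_Rg)\le a_i(g).$$
Since $\kappa=1$, tensorization of entropy gives the edge-isoperimetric inequality
$$I(\mathbf 1_{A^c})=I(\mathbf 1_A)\ge\operatorname{Ent}\mathbf 1_A=\mu(A)\ln\frac1{\mu(A)}. \tag{3}$$

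The next lemma is a form of hypercontractivity for erasures; compare [NW].

**Lemma 3.** If $W:\Omega^n\to[0,1]$, $R$ is $\rho$-random and $0<\alpha\le1/(2B)$, then
$$\mathbb E(E_RW)^{1+\alpha}\le(\mathbb EW)^{1+\rho\alpha(1-B\alpha)}.$$

*Proof.* Put $r=\rho/(1+\alpha\ln(1/\omega))$, $q=1+\alpha$ and $s=q-\alpha r$. We claim that $\|E_RW\|_q\le\|W\|_s$ for all $W\ge0$, where the left norm is over both $R$ and $x$. By Minkowski's integral inequality it suffices to treat $n=1$.

Normalize $\mathbb EW=1$, so that $W\le1/\omega$. For $t>1$, Taylor's formula gives
$$\psi(t):=\mathbb EW^t-1=t(t-1)\,\mathbb E\int_1^W(W-y)y^{t-2}\,dy.$$
For $y\le1/\omega$ we have $y^{s-2}\ge\omega^{\alpha r}y^{q-2}$. By Bernoulli's inequality,
$$\|W\|_s^q\ge1+\tfrac qs\psi(s)\ge1+(1-r)\omega^{\alpha r}\psi(q)\ge1+(1-\rho)\psi(q)=\|E_RW\|_q^q.$$
This proves the claim. For $0\le W\le1$ we have $\|W\|_s^q\le(\mathbb EW)^{q/s}$, and $q/s\ge1+\alpha r/(1+\alpha)\ge1+\rho\alpha(1-B\alpha)$. ∎

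From now on we consider sequences of functions, in arbitrary dimensions, together with a parameter $L\to\infty$. Asymptotic notation refers to the sequence. We call $g:\Omega^n\to[0,1]$ **$L$-spread** if
$$\sum_ia_i=O(L),\qquad\sum_{i:\,a_i>e^{-L}}a_i=o(1).$$

**Lemma 4.** If $g$ is $L$-spread and $R$ is $\rho$-random, then $\mathbb E(E_Rg-\mathbb Eg)^2\le e^{-c\rho L}+o(1)$, where $c=1/(8B)$.

*Proof.* The left side equals $\sum_{S\neq\emptyset}(1-\rho)^{|S|}\|g_S\|^2$. Sets with $|S|>cL$ contribute at most $e^{-c\rho L}$. Sets containing some $i$ with $a_i>e^{-L}$ contribute $o(1)$, because $\sum_{S\ni i}\|g_S\|^2=w_i\le a_i$.

For a $\frac12$-random $R'$, Lemma 3 with $W=|\Delta_ig|$ and $\alpha=1/(2B)$ gives
$$\sum_{S\ni i}2^{-|S|}\|g_S\|^2=\mathbb E(E_{R'}\Delta_ig)^2\le a_i^{1+c}.$$
So the remaining sets contribute at most $2^{cL}e^{-cL}\sum_ia_i=o(1)$. ∎

## 3. Regularization

If $w_i>0$, let $\nu_i$ be the probability measure with density $u_i^2/w_i$ with respect to $\mu$. Let $\mathrm{TC}_i$ be its relative entropy with respect to the product of its marginals. If $w_i=0$, put $\mathrm{TC}_i=0$. An $L$-spread function is **$L$-regular** if

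- (R1) $\sum_iu_i^2\le L^3$ pointwise;
- (R2) $\sum_S|S|^3\|g_S\|^2=O(L^3)$;
- (R3) $\sum_j\mathbb E\big(\sum_iu_{ij}^2\big)^2=O(L^3)$;
- (R4) $\sum_iw_i\mathrm{TC}_i=O(L^2/\ln L)$.

**Proposition 5.** Let $f$ be Boolean and $L_0$-spread, with $\mathbb Ef\to p$ and $I(f)\le CL_0$. For each fixed $C'>C$ there are $L\to\infty$ and $L$-regular functions $g$ with $\mathbb Eg\to p$ and, eventually,
$$I(g)/L+\mathbb E\min\{g,1-g\}\le C'.$$

*Proof.* **Smoothing.** Let $\zeta=\tau/L_0$ for a constant $\tau>0$. Define $\mathcal NF(x)=\mathbb EF(y)$, where $y$ is obtained from $x$ by resampling each coordinate independently with probability $\zeta$. Put
$$g_0=\mathcal Nf=\sum_S(1-\zeta)^{|S|}f_S.$$
Then $g_0$ is $L_0$-spread and $I(g_0)\le CL_0$. By (1), we can fix $\tau$ so small that $\mathbb E|f-g_0|\le(C'-C)/3$. Also
$$\sum_S|S|^k\|(g_0)_S\|^2=O(L_0^k)\qquad(k=2,3). \tag{4}$$

Suppose $|F|\le1$. Fix $x$ and put $\phi_i(z)=\mathbb E[F(y)\mid y_i=z]$. On the $i$-fiber through $x$, the function $\mathcal NF$ equals $(1-\zeta)\phi_i$ plus a constant. The law of $y_i$ dominates $\zeta\pi$, and the $y_i$ are independent. Therefore
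$$\zeta\sum_i\operatorname{Var}_i(\mathcal NF)(x)\le\sum_i\operatorname{Var}\phi_i(y_i)\le\operatorname{Var}F(y)\le1.$$
In the rest of this proof $u_i$ and $u_{ij}$ refer to $g_0$. Taking $F=f$ and $F=\Delta_jf$ gives, pointwise,
$$\sum_iu_i^2\le L_0/\tau,\qquad\sum_iu_{ij}^2\le L_0/\tau. \tag{5}$$

**Choosing the restriction density.** Let $R$ be $\rho$-random. Let $g:\Omega^R\to[0,1]$ be obtained from $g_0$ by fixing the other coordinates at random. Define the polynomial
$$\mathcal G(\rho)=\sum_i\mathbb E\operatorname{Ent}_R(u_i^2).$$
The chain rule for entropy gives $\mathcal G'(\rho)=\sum_{i,k}\mathbb E\operatorname{Ent}_k(E_{R\setminus\{k\}}u_i^2)$. For $i\in R$,
$$w_i(g)\,\mathrm{TC}_i(g)=\operatorname{Ent}_R(u_i^2)-\sum_{k\in R}\operatorname{Ent}_k(E_{R\setminus\{k\}}u_i^2).$$
The right side does not depend on whether $i\in R$. Hence
$$\mathbb E\sum_{i\in R}w_i(g)\,\mathrm{TC}_i(g)=\rho\big(\mathcal G(\rho)-\rho\mathcal G'(\rho)\big). \tag{6}$$
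In particular $\mathcal G-\rho\mathcal G'\ge0$. By (1), (2) and (4),
$$\int_0^1\frac{\mathcal G-\rho\mathcal G'}{\rho^2}\,d\rho=\mathcal G'(0)-\mathcal G(1)\le\sum_{i,k}\mathbb E\operatorname{Ent}_k(u_i^2)=O(L_0^2).$$
So some $\rho\in[L_0^{-1/2},1]$ satisfies $(\mathcal G-\rho\mathcal G')/\rho=O(L_0^2/\ln L_0)$. Fix this $\rho$, and put
$$L_1=\rho L_0\ge\sqrt{L_0},\qquad\alpha=L_1^{-1/3},\qquad L=(1-2B\alpha)L_1.$$
Then $L\sim L_1$, and (6) shows that (R4) holds in expectation.

**The other conditions.** Condition (R1) follows from (5). Condition (R2) holds in expectation by (4) and the bound $\mathbb E|S\cap R|^3=O(1+\rho^3|S|^3)$. By (5), the expectation of the sum in (R3) is at most
$$\rho^2(L_1/\tau+1)\sum_{i,j}\mathbb Eu_{ij}^2=O(L^3).$$

For $i\in R$ we have $a_i(g)=E_Ru_i$, so $\mathbb E\sum_{i\in R}a_i(g)=O(L)$. Coordinates with $a_i(g_0)>e^{-L_0}$ contribute $o(1)$ to this expectation. Summing over the other coordinates, Lemma 3 gives
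$$\mathbb E\sum_{i\in R}a_i(g)\mathbf 1\{a_i(g)>e^{-L}\}\le e^{\alpha L}\,O(L_1)\,e^{-\alpha(1-B\alpha)L_1}=O(L_1)e^{-B\alpha^2L_1}=o(1).$$
By Lemma 4, the mean of $g$ tends to $p$ in probability.

Finally, consider the nonnegative random variable $I(g)/L_1+\mathbb E_x\min\{g,1-g\}$. Its expectation is at most $C+(C'-C)/3$. By Markov's inequality, it is at most $C+2(C'-C)/3$ with probability bounded away from zero. Markov's inequality also shows that the other requirements hold with probability as close to $1$ as we wish, if their implicit constants are large enough. So some restriction satisfies all of them. ∎

## 4. An ordered partition

The next proposition is the main step. It produces blocks that remain exponentially uninfluential even after all earlier blocks have been revealed.

**Proposition 6.** Let $g$ be $L$-regular. There is an ordered partition $J_1,\dots,J_m$ of the coordinates with the following property. Put $S_t=J_1\cup\dots\cup J_t$ and
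$$Y_t=\mathbb E\Big[\sum_{i\in J_t}u_i^2\ \Big|\ x_{S_{t-1}}\Big].$$
Then for every fixed $\varepsilon>0$,
$$\sum_t\mathbb E\big[Y_t;\ Y_t>e^{-(1-\varepsilon)L}\big]=o(L). \tag{7}$$

*Proof.* By (1), (R2) and Hölder's inequality, $\sum_{i,j}\mathbb Eu_{ij}^2=O(L^2)$. Put $\eta=(\ln L)^{-1/12}$. Call $i$ *good* if
$$0<a_i\le e^{-L},\qquad a_i\le Lw_i/4,\qquad \mathrm{TC}_i+\ln2\le\omega\eta^8L/4.$$
Since $g$ is $L$-spread and satisfies (R4),
$$\sum_{i\text{ not good}}w_i=O(\eta^4L). \tag{8}$$

**Step 1: the marginals.** Let $1+\beta_{ik}$ be the density of the $k$-th marginal of $\nu_i$, and put $\beta_i(x)=\sum_k\beta_{ik}(x_k)$. Then
$$\|\beta_i\|^2=\sum_k\|\beta_{ik}\|^2,\qquad \mathbb E_{\nu_i}\beta_j=\langle\beta_i,\beta_j\rangle.$$
Relative entropy decreases under projection and is at most the $\chi^2$-divergence. So for every set $S$ of coordinates,
$$D\big((\nu_i)_S\,\|\,\mu_S\big)\le\mathrm{TC}_i+\sum_{k\in S}\|\beta_{ik}\|^2. \tag{9}$$
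Since $u^2\ln(1/u^2)\le u$, a good $i$ has $D(\nu_i\|\mu)\ge\ln(1/w_i)-a_i/w_i\ge3L/4$. Thus
$$\|\beta_i\|^2\ge L/2\qquad(i\text{ good}). \tag{10}$$

Let $i,j$ be good and put $\xi=\beta_j-\langle\beta_i,\beta_j\rangle$. We have $\|\beta_{jk}\|_\infty^2\le\|\beta_{jk}\|^2/\omega$. Under the product of the marginals of $\nu_i$, Hoeffding's lemma therefore gives $\mathbb Ee^{s|\xi|}\le2e^{s^2\|\beta_j\|^2/(2\omega)}$ for $s>0$. The variational formula for relative entropy, optimized over $s$, yields
$$\mathbb E_{\nu_i}|\xi|\le\|\beta_j\|\sqrt{2(\mathrm{TC}_i+\ln2)/\omega}\le\eta^4\|\beta_j\|^2.$$
Hence
$$\nu_i\big\{|\beta_j-\langle\beta_i,\beta_j\rangle|>\eta\|\beta_j\|^2\big\}\le\eta^3. \tag{11}$$

For good $j$ define
$$T_j=\big\{x:\ u_j(x)>\eta,\ \ \big|\beta_j(x)-\|\beta_j\|^2\big|\le\eta\|\beta_j\|^2\big\}.$$
For other $j$ put $T_j=\emptyset$. For good $i$ let
$$A_i=\{j:\nu_i(T_j)\ge\eta\}.$$
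If $j\in A_i$, then $j$ is good and some point of $T_j$ lies outside the event in (11). Therefore $\langle\beta_i,\beta_j\rangle\ge(1-2\eta)\|\beta_j\|^2$, which gives
$$\|\beta_i-\beta_j\|^2\le\|\beta_i\|^2-(1-4\eta)\|\beta_j\|^2\qquad(j\in A_i). \tag{12}$$

**Step 2: $\beta_i$ is mostly supported on $A_i$.** We prove
$$\sum_{i\text{ good}}w_i\|\beta_i\|^2=O(L^2),\qquad\sum_{i\text{ good}}w_i\sum_{j\notin A_i}\|\beta_{ij}\|^2=O(\sqrt\eta\,L^2). \tag{13}$$
We have $w_i\beta_{ij}=\mathbb E[\Delta_j(u_i^2)\mid x_j]$. Minkowski's inequality and (2) give
$$w_i\|\beta_{ij}\|\le\tfrac2\omega\,\mathbb E[u_iu_{ij}].$$
The first part of (13) follows by Cauchy–Schwarz.

Let $U_{ij}$ be the union of the $i$-fibers that meet $T_j$. The density of $\nu_i$ does not depend on $x_i$, so $\nu_i(U_{ij})\le\eta/\omega$ when $j\notin A_i$. Applying Cauchy–Schwarz separately on $U_{ij}$ and on its complement gives, for such $j$,
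$$w_i\|\beta_{ij}\|^2\le\frac8{\omega^2}\Big(\frac\eta\omega\,\mathbb Eu_{ij}^2+\mathbb E[u_{ij}^2;U_{ij}^c]\Big).$$
It remains to show that $\sum_{i\ne j}\mathbb E[u_{ij}^2;U_{ij}^c]=O(\sqrt\eta L^2)$.

Put $T_j'=\{u_j>\eta\}\setminus T_j$. An $i$-fiber outside $U_{ij}$ either meets $T_j'$ or has $u_j\le\eta$ throughout.

For the first kind of fiber, (8) and (11) with $i=j$ give
$$\sum_j\mu(T_j')\le\eta^{-2}\sum_j\mathbb E[u_j^2;T_j']=O(\eta L).$$
Since $u_{ij}$ does not depend on $x_i$, these fibers contribute at most
$$\frac1\omega\sum_j\mathbb E\Big[\sum_iu_{ij}^2;\ T_j'\Big]\le O(\eta L)^{1/2}\,O(L^3)^{1/2},$$
by Cauchy–Schwarz and (R3).

Let $V_{ij}$ be the union of the $i$-fibers on which $u_j\le\eta$ throughout. This event depends on neither $x_i$ nor $x_j$. Let $c_j$ be $\Delta_jg$ truncated to the interval $[-\eta/\sqrt\omega,\eta/\sqrt\omega]$. On $V_{ij}$ we have $c_j=\Delta_jg$. Everywhere $\operatorname{Cov}_i(c_j,\Delta_jg)\ge0$, because truncation is monotone. Hence
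$$\sum_{i\neq j}\mathbb E[u_{ij}^2;V_{ij}]\le\sum_{i,j}\mathbb E\operatorname{Cov}_i(c_j,\Delta_jg)=\sum_j\Big\langle c_j,\sum_i\Delta_i\Delta_jg\Big\rangle\le\Big(\sum_j\|c_j\|^2\Big)^{1/2}\Big(\sum_S|S|^3\|g_S\|^2\Big)^{1/2}.$$
Since $\|c_j\|^2\le\eta a_j/\sqrt\omega$, this is $O(\sqrt\eta L^2)$ by (R2). This proves (13).

**Step 3: a random partition.** Let $\upsilon$ be uniform in $[0,1]$. Give each good $i$ the *level*
$$\ell(i)=\big\lfloor\eta^{-1/2}\ln\|\beta_i\|^2+\upsilon\big\rfloor.$$
Independently, take one sequence of independent uniform points of $[n]\times[0,1/\omega]$. Let the *label* $k(i)$ be the first coordinate of the first point that falls in
$$Q_i=\{(k,s):0\le s\le\|\beta_{ik}\|^2\}.$$
Then
$$\Pr[k(i)=k]=\frac{\|\beta_{ik}\|^2}{\|\beta_i\|^2},\qquad\Pr[k(i)\ne k(j)]\le\frac{|Q_i\triangle Q_j|}{|Q_i\cup Q_j|}\le\frac{\|\beta_i-\beta_j\|\,\|\beta_i+\beta_j\|}{\|\beta_i\|^2}. \tag{14}$$

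Call $i$ *retained* if it is good and $k(i)\in A_i$. Group the retained coordinates into blocks according to the pair $(\ell(i),k(i))$. Order these blocks by decreasing level, breaking ties arbitrarily. All other coordinates form the last block $J_m$. By (8), (10), (13) and (14),
$$\mathbb E\sum_{i\in J_m}w_i=o(L).$$

Fix a good $i$ and some $j\in A_i$. If $i$ is retained and $j$ lies in an earlier block, then one of two events occurs.

- *$\ell(j)>\ell(i)$.* By (12), $\ln\|\beta_j\|^2\le\ln\|\beta_i\|^2+O(\eta)$. So this event has probability $O(\sqrt\eta)$.
- *$\ell(j)=\ell(i)$ and $k(j)\neq k(i)$.* Equal levels are possible only if the two logarithms differ by at most $\sqrt\eta$. In that case (12) gives $\|\beta_i-\beta_j\|^2=O(\sqrt\eta)\|\beta_i\|^2$. By (14), this event has probability $O(\eta^{1/4})$.

Combining these bounds with (13) and Markov's inequality, we can fix a partition such that
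$$\sum_{i\in J_m}w_i=o(L),\qquad\sum_{t<m}\sum_{i\in J_t}w_i\sum_{j\in S_{t-1}}\|\beta_{ij}\|^2=o(L^2). \tag{15}$$

**Step 4: verification.** The last block contributes $o(L)$ to (7). Let $t<m$, and let $k$ be the label of $J_t$. Then $k$ is good and belongs to $A_i$ for every $i\in J_t$. By (R1),
$$\eta\,\mathbb EY_t=\eta\sum_{i\in J_t}w_i\le\sum_{i\in J_t}\mathbb E[u_i^2;T_k]\le L^3\mu(T_k)\le L^3a_k/\eta.$$
Thus $\mathbb EY_t\le L^4e^{-L}$. The functional $\operatorname{Ent}$ is convex and homogeneous, so (9), (R4) and (15) give
$$\sum_{t<m}\operatorname{Ent}Y_t\le\sum_{t<m}\sum_{i\in J_t}w_i\,D\big((\nu_i)_{S_{t-1}}\,\|\,\mu_{S_{t-1}}\big)=o(L^2).$$
Finally, $y\ln y\ge-1$ implies
$$(\varepsilon L-4\ln L)\,\mathbb E\big[Y_t;Y_t>e^{-(1-\varepsilon)L}\big]\le\operatorname{Ent}Y_t+\mathbb EY_t.$$
Summing over $t<m$ proves (7). ∎

## 5. Revealing the blocks

**Proposition 7.** If $g$ is $L$-regular and $\mathbb Eg\to p$, then
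$$\Lambda(p)\le\liminf\big(I(g)/L+\mathbb E\min\{g,1-g\}\big).$$

*Proof.* **Step 1: a potential.** For $M\ge2$, let $\Phi$ be symmetric about $1/2$, with $\Phi(0)=0$ and
$$\Phi'(a)=\min\{1+\ln(1-a),\ M(\tfrac12-a)\}\qquad(0\le a\le\tfrac12).$$
Then $\Phi$ is concave, $\Phi'$ is $M$-Lipschitz, $0\le\Phi\le\Lambda$, and $\Phi\to\Lambda$ as $M\to\infty$.

We have $\Phi'(a)+\Phi(a)/(1-a)\le1$. For $a\le1/2$ this follows from $\Phi(a)\le-(1-a)\ln(1-a)$. For $a\ge1/2$ it follows from $\Phi'(a)\le0$ and $\Phi(a)\le1-a$. For $b>a$, concavity gives $\Phi(b)\ge\Phi(a)(1-b)/(1-a)$. These facts, symmetry and the Lipschitz bound imply
$$\Phi(a)+\Phi'(a)(b-a)-\Phi(b)\le\min\{|b-a|,\ M(b-a)^2\}\qquad(a,b\in[0,1]). \tag{16}$$

For a $[0,1]$-valued function $G$ on a power of $\Omega$, put $\operatorname{gap}(G)=\Phi(\mathbb EG)-\mathbb E\Phi(G)$. By (16), $\operatorname{gap}(G)\le M\operatorname{Var}G$.

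Suppose now that $\operatorname{Var}G\le\theta<z^2$ with $z>0$, and put $a=\mathbb EG$. The sets $\{G>s\}$ for $s>a+z$, and $\{G\le s\}$ for $s<a-z$, have measure at most $\theta/z^2$. Integrating (3) over these $s$ gives
$$I(G)\ge\ln(z^2/\theta)\,\mathbb E(|G-a|-z)_+.$$
For $y\ge0$ we have $\min\{y,My^2\}\le(y-z)_++Mzy$. Also $\mathbb E|G-a|=O(I(G))$ by (1). So (16) yields
$$\operatorname{gap}(G)\le\Big(\frac1{\ln(z^2/\theta)}+O(Mz)\Big)I(G)\qquad\text{if }\operatorname{Var}G\le\theta. \tag{17}$$

**Step 2: the martingale.** Fix an integer $d\ge2(B+3)$, put $\varepsilon=1/d$, and fix a large constant $K$. Let $R_1,\dots,R_d$ be independent $\sigma$-random sets, where $\sigma=K/(dL)$, and let $R$ be their union. Using the partition of Proposition 6, let $\mathcal F_t$ be generated by $R_1,\dots,R_d$, $x_{R^c}$ and $x_{S_t}$. Put
$$Z_t=\mathbb E[g\mid\mathcal F_t]=E_{R\setminus S_t}g.$$
Thus $Z_0=E_Rg$ and $Z_m=g$.

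Given $\mathcal F_{t-1}$, the variable $Z_t$ is a function $G_t$ of $x_{J_t\cap R}$. Let $v_t=\operatorname{Var}G_t$. Averaging does not increase influences, and $\Pr[i\in R]\le K/L$. Therefore
$$\mathbb E\Phi(Z_0)-\mathbb E\Phi(g)=\sum_t\mathbb E\operatorname{gap}(G_t),\qquad\sum_t\mathbb E\,I(G_t)\le\frac KL\,I(g). \tag{18}$$

**Step 3: large conditional variances are negligible.** Put $\theta_0=e^{-K(1-(B+3)\varepsilon)}$ and $\theta=d\theta_0$. Let $C_0$ be a constant with $\sum_iw_i\le C_0L$. We claim that
$$\sum_t\mathbb E[v_t;v_t>\theta]\le C_0\,dK\,e^{-\varepsilon^2K}+o(1). \tag{19}$$

For $1\le s\le d$ let
$$W_{t,s}=(g-E_{J_t\cap R_s}g)^2,\qquad X_{t,s}=\mathbb E[W_{t,s}\mid\mathcal F_{t-1}].$$
Given $\mathcal F_{t-1}$, take the Efron–Stein decomposition of $g$ in the unrevealed coordinates. Then $v_t$ is the weight on nonempty subsets of $J_t\cap R$, and $X_{t,s}$ is the weight on sets meeting $J_t\cap R_s$. Hence $v_t\le\sum_sX_{t,s}$. Considering the largest summand and using symmetry in $s$, we get
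$$\mathbb E[v_t;v_t>\theta]\le d^2\,\mathbb E[X_{t,1};X_{t,1}>\theta_0]. \tag{20}$$

Let $y_t=\mathbb E[W_{t,1}\mid R_1,x_{S_{t-1}}]$. By the Efron–Stein inequality,
$$y_t\le\sum_{i\in J_t\cap R_1}\mathbb E[u_i^2\mid x_{S_{t-1}}].$$
Thus $y_t\le Y_t$ and $\mathbb E[y_t\mid x_{S_{t-1}}]\le\sigma Y_t$. By (7),
$$\sum_t\mathbb E\big[X_{t,1};Y_t>e^{-(1-\varepsilon)L}\big]\le\sigma\cdot o(L)=o(1).$$

Now condition on $R_1$ and $x_{S_{t-1}}$, and assume $Y_t\le e^{-(1-\varepsilon)L}$. The set $R'=R_2\cup\dots\cup R_d$ is independent of the conditioning. It is $\rho'$-random, with $\rho'L\to(1-\varepsilon)K$. The function $X_{t,1}$ is a further average of $E_{R'\setminus S_{t-1}}W_{t,1}$. For large $L$, Jensen's inequality and Lemma 3 give
$$\mathbb E\big[X_{t,1}^{1+\varepsilon}\mid R_1,x_{S_{t-1}}\big]\le y_t^{1+\rho'\varepsilon(1-B\varepsilon)}\le y_t\,e^{-\varepsilon K(1-(B+2)\varepsilon)}.$$
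Dividing by $\theta_0^{\varepsilon}$, the conditional expectation of $X_{t,1}\mathbf 1\{X_{t,1}>\theta_0\}$ is at most $y_te^{-\varepsilon^2K}$. Since $\sum_t\mathbb Ey_t\le\sigma C_0L=C_0K/d$, the claim (19) follows from (20).

**Step 4: conclusion.** In (18), use (17) with $z=K^{-2}$ when $v_t\le\theta$, and use $\operatorname{gap}(G_t)\le Mv_t$ otherwise. Lemma 4 and (16) give $\mathbb E\Phi(Z_0)\ge\Phi(p)-Me^{-cK}-o(1)$. Also $\Phi(g)\le\min\{g,1-g\}$. Altogether,
$$\begin{aligned}\Phi(p)\le{}&\mathbb E\min\{g,1-g\}+\Big(\frac{K}{K(1-(B+3)\varepsilon)-\ln(dK^4)}+O(M/K)\Big)\frac{I(g)}L\\&+M\big(e^{-cK}+C_0dKe^{-\varepsilon^2K}\big)+o(1).\end{aligned}$$
The ratio $I(g)/L$ is bounded. Let $L\to\infty$, then $K\to\infty$, then $d\to\infty$, and finally $M\to\infty$. ∎

## 6. Proof of Theorem 1

### Finite $\Omega$

Normalize $\kappa=1$. If the theorem fails, there are $\varepsilon\in(0,1)$ and a sequence of nonconstant functions with $\delta\to0$ and
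$$\sum_iI_i(f)^2\le\delta p(1-p),\qquad I(f)<(1-\varepsilon)\Lambda(p)\ln(1/\delta).$$
Replacing $f$ by $1-f$ and passing to a subsequence, assume that $p\to p_0\in[0,1/2]$.

Suppose first that $p_0>0$. Put $L_0=\ln(1/\delta)-\sqrt{\ln(1/\delta)}$. Then
$$\sum_{i:\,a_i>e^{-L_0}}a_i\le e^{L_0}\sum_ia_i^2=o(1),$$
so $f$ is $L_0$-spread. Propositions 5 and 7 give $\Lambda(p_0)\le(1-\varepsilon/2)\Lambda(p_0)$, a contradiction. From the first hypothesis, this argument used only $\sum_iI_i^2=O(\delta)$.

Suppose now that $p_0=0$. Let $F$ be the OR of $N=\lfloor(\ln2)/p\rfloor$ copies of $f$ on disjoint variables. Then $\mathbb EF\to1/2$, and each influence is multiplied by $(1-p)^{N-1}\to1/2$. Since $\Lambda(p)\le p$ and $\Lambda(1/2)=(\ln2)/2$,
$$\sum_iI_i(F)^2=O(\delta),\qquad I(F)\le(1-\varepsilon+o(1))\Lambda(1/2)\ln(1/\delta).$$
The first case rules this out.

### The continuous cube

Normalize $\kappa=1$ and put $\bar h(t)=\varphi(\min\{t,1-t,1/e\})$. This function is continuous and admissible, and $\varphi\le\bar h\le h$. So it suffices to treat $h=\bar h$.

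We use Keller's monotonization theorem [K, Theorem 3 of the arXiv version]: for continuous concave $h:[0,1]\to[0,1]$ and Borel $f:[0,1]^n\to\{0,1\}$, there is a monotone Boolean function with the same mean and with no larger $h$-influence in any coordinate. Thus we may assume that $f$ is monotone, with $0<p<1$.

Fix an integer $b\ge3$. Let $f_m$ be obtained from $f$ by rounding each argument down to a multiple of $b^{-m}$. Monotone functions are Riemann integrable, so $f_m\to f$ in $L^1$. Hence the means and the $\bar h$-influences converge. As in [BKKKL], regard $f_m$ as a function $F_m$ of $nm$ uniform digits, here in base $b$.

**Claim.** The total influence on $F_m$ of the digits of $x_i$ is at most $(1+2/\ln b)\,I_i(f_m)$.

It suffices to check this on one nonconstant fiber. By complementing the function and reflecting the digits if necessary, we may assume that the fiber is $\mathbf 1\{x<\theta\}$, where $0<\theta\le1/2$ is a multiple of $b^{-m}$.

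Number the digits from $0$. Digit $k$ matters only if the earlier digits agree with those of $\theta$, which has probability $b^{-k}$. In that case the mean over digit $k$ is one of two consecutive multiples of $1/b$, and its expectation is the fractional part $\{b^k\theta\}$. So digit $k$ has influence $b^{-k}\bar h_b(\{b^k\theta\})$, where $\bar h_b\le\bar h$ is the linear interpolation of $\bar h$ between multiples of $1/b$.

Choose $r\ge0$ with $b^{-r-1}\le\theta<b^{-r}$, and put $y=b^r\theta$. Each digit $k<r$ contributes $\theta\ln b$. Digit $r$ contributes at most $b^{-r}\bar h(y)$. The later digits together contribute at most $b^{-r-1}$.

If $r=0$, the total is at most $\bar h(\theta)+1/b\le(1+1/\ln b)\bar h(\theta)$. If $r\ge1$, we use $\bar h(y)\le\varphi(y)+y$, and the total is at most $\varphi(\theta)+2\theta\le(1+2/\ln b)\bar h(\theta)$. This proves the claim.

For large $m$, the claim shows that the squared influences of $F_m$ sum to at most $10\delta\operatorname{Var}F_m$. On the digit alphabet, $\bar h$ has $\kappa\ge1$. Apply the finite case with $\varepsilon/2$, and let $m\to\infty$. For $\delta$ small in terms of $b$ and $\varepsilon$, this gives
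$$(1+2/\ln b)\,I(f)\ge(1-\varepsilon/2)\Lambda(p)\ln\frac1{10\delta}.$$
Choosing $b$ large and then $\delta_0$ small completes the proof. ∎

## 7. Proof of Theorem 2

**(a)** Assume $\kappa>0$. If $\sum_iI_i^2\ge\kappa^2\Lambda(p)^2\ln^2n/n$, we are done. Otherwise Theorem 1 applies with $\delta=\kappa^2\ln^2n/n$, because $\Lambda(p)^2\le p(1-p)$. It gives $I(f)\ge(1-o(1))\kappa\Lambda(p)\ln n$, and Cauchy–Schwarz finishes the proof.

**(b)** We use tribes [BL] with small overlaps, so that every $n$ is covered. By symmetry assume $p\le1/2$. Put $\lambda=\ln\frac1{1-p}$, so that $\Lambda(p)=\lambda e^{-\lambda}$. Fix $A\subset\Omega$ with $q=\pi(A)\in(0,1)$. Let $r=\lceil\ln n/\ln(1/q)\rceil$, so that $q/n<q^r\le1/n$. Choose a prime $P\le n/r$ with $P\sim n/r$.

Index $rP$ of the variables by $\{1,\dots,r\}\times\mathbb F_P$. Consider the lines
$$\{(a,sa+t):1\le a\le r\},\qquad s,t\in\mathbb F_P,$$
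listed slope by slope. Two lines share at most one variable. Call a line *satisfied* if all its variables lie in $A$. Let $f^{(m)}$ indicate that one of the first $m$ lines is satisfied.

For $m=O(n)$, each variable lies on at most $d=\lceil m/P\rceil=O(r)$ of these lines. The Harris and Janson inequalities [AS] give
$$(1-q^r)^m\le\Pr[f^{(m)}=0]\le\exp\big(-mq^r+mrd\,q^{2r-1}\big).$$
Thus $\Pr[f^{(m)}=0]=e^{-mq^r}+o(1)$. The same estimate holds after deleting the at most $rd$ lines that meet a given line.

Take the least $m$ with $\mathbb Ef^{(m)}\ge p$. Then
$$mq^r\to\lambda,\qquad dq^r\sim\lambda r/n,\qquad 0\le\mathbb Ef^{(m)}-p\le1/n.$$
A nonconstant $i$-fiber has mean $q$. On such a fiber, some line through $i$ has all its other variables in $A$, and no line disjoint from that line is satisfied. Hence
$$I_i(f^{(m)})\le h(q)\,d\,q^{r-1}(e^{-\lambda}+o(1))=(1+o(1))\frac{h(q)}{\varphi(q)}\Lambda(p)\frac{\ln n}n.$$
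Letting $h(q)/\varphi(q)$ approach $\kappa$ sufficiently slowly gives the stated bound.

It remains to make the mean exact. On $[0,1]^n$, take $A=[0,q]$. By the intermediate value theorem, multiplying $q$ by a suitable factor $1-o(1/r)$ makes the mean exactly $p$. This preserves the estimates, since $h$ is continuous on $(0,1)$. On the uniform cube with $p=1/2$, remove a set of measure at most $1/n$ from the support. This changes each influence by $O(1/n)$. ∎
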